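\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Ergodic optimization for analytic observables]{Ergodic optimization theory for real analytic observables of Axiom A flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weighted ergodic optimization for two classes of real analytic Axiom A flows with conformal unstable bundle. One class consists of dissipative flows. The other contains the geodesic flow of every closed hyperbolic manifold, in every dimension. For an open, dense and prevalent set of real analytic observables, we prove that the minimizing measure is unique and is carried by a closed orbit.
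\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Context and motivation.}
Ergodic optimization asks which invariant measures give an observable its least average. Hunt and Ott \cite{HO} conjectured that, for a chaotic system and a typical smooth observable, the answer is a periodic orbit. Yuan and Hunt \cite{YH} gave a topological form of this conjecture for expanding and Axiom A systems. See \cite{J} for a survey.

Much is known in low regularity. Contreras \cite{Co} treated Lipschitz observables of expanding maps. Huang, Lian, Ma, Xu and Zhang treated H\"older and $C^1$ observables of hyperbolic maps \cite{H1} and of Axiom A attractors of flows \cite{H2}. Hao, Koval and Li \cite{HKL} proved the measure-theoretic form for Lipschitz observables of subshifts of finite type. These proofs perturb the observable at the scale of the gap of a long periodic orbit. Such perturbations are large in smoother norms, and the last section of \cite{H2} leaves higher regularity open.

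Real analytic observables admit no localized perturbation at all. The closest earlier result is due to Gao, Shen and Zhang \cite{GSZ}, who proved the conjecture for analytic observables of analytic expanding circle maps. Their proof uses the order of the circle and the one-dimensional theorem of Gao and Shen \cite{GS}. We know of no earlier result for analytic observables of a hyperbolic flow.

\medskip
\noindent{\bf Summary of the results.}
The following is a special case of Theorem \ref{T:main}.

\medskip
\noindent{\bf Theorem A.} {\it Consider the geodesic flow of a closed hyperbolic manifold of any dimension, or an Axiom A attractor of a volume contracting analytic flow on a three-manifold. Let $\HH$ be the Banach space of real observables with a bounded holomorphic extension to a given small complex neighborhood of the phase space. For an open, dense and prevalent set of $u\in\HH$, the minimizing measure of $u$ is unique, is carried by a closed orbit, and is unchanged by $C^1$-small perturbations of $u$.}

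\medskip
The same proof covers Gevrey, $C^\infty$ and $C^r$ observables, and weights. It does not settle the conjecture for arbitrary Axiom A flows; Section \ref{S:further} says what is missing.

\medskip
\noindent{\bf Remarks on techniques of the proof.}
We do not construct the optimal orbit. We add a Gaussian analytic function, assume that the minimizing set $K$ is infinite, and derive a contradiction in three stages.

(1) If several pasts and futures can be exchanged across a common word of $K$, then an alternating sum of the observable nearly vanishes. This is unlikely, and it limits the number of words of $K$. The use of transversality follows Tsujii \cite{Ts} and \cite{GSZ}.

(2) Few words force the minimal average to be almost affine in each parameter, on intervals that are not too short. This comes from a version of Gusfield's bound for parametric shortest paths \cite{Gu,GR}. It sharpens (1), and we alternate between the two estimates until $K$ has almost linear complexity.

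(3) We then show that the relevant extension graphs of $K$, in the sense of \cite{Ca,Be}, are forests. This produces two almost optimal periodic orbits with visibly different statistics, which (2) forbids.

\medskip
\noindent{\bf Structure of this paper.}
Section \ref{S:setting} gives the setting and the main theorem. Section \ref{S:tools} states the tools, and Section \ref{S:proof} proves the theorem. Section \ref{S:tech} contains the proofs of the technical lemmas. Section \ref{S:further} discusses other Axiom A flows.

\section{Main setting and results}\label{S:setting}

Let $\Phi=\{\phi_t\}$ be a real analytic flow on a closed real analytic manifold $M$.

\begin{defn}
A nonempty compact invariant set $\Lambda$ is an \emph{Axiom A set} if it contains no fixed point, is hyperbolic, and is the maximal invariant set of one of its neighborhoods.
\end{defn}

Attractors and Anosov flows are included. Write $E^u,E^s$ for the unstable and stable bundles. We assume that the following hold at all points of $\Lambda$, for all $t\ge0$ and some $C,c>0$.
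\begin{itemize}
\item[H1)] $\|D\phi_t|_{E^u}\|\,\|(D\phi_t|_{E^u})^{-1}\|\le C$.
\item[H2)] One of the following holds:
\begin{itemize}
\item[a)] $\|D\phi_t|_{E^s}\|\,\|D\phi_t|_{E^u}\|\le Ce^{-ct}$;
\item[b)] $\|D\phi_t|_{E^s}\|\,\|D\phi_t|_{E^u}\|\le C$, and the weak stable manifolds of $\Lambda$ are leaves of an analytic foliation of a neighborhood of $\Lambda$.
\end{itemize}
\end{itemize}
Geodesic flows of hyperbolic manifolds satisfy H1) and H2b). Volume contracting flows in dimension three satisfy H1) and H2a).

Fix a positive weight $\psi\in C^2(M)$. An invariant probability measure $\nu$ on $\Lambda$ is \emph{minimizing} for $u$ if it minimizes $\int u\,d\nu/\int\psi\,d\nu$. Call $u$ \emph{locked} if one periodic measure is the unique minimizing measure of every function in a $C^1$ neighborhood of $u$.

Embed $M$ analytically in the cube $(0,2\pi)^{d_0}$. Fix $R>0$. List the functions
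\[
e^{-(R+1)|k|}\cos(k\cdot x),\qquad e^{-(R+1)|k|}\sin(k\cdot x),\qquad k\in\mathbb Z^{d_0},
\]
as $g_1,g_2,\dots$, in order of increasing $|k|$. Let $\xi_j$ be independent standard Gaussian variables. Then $\mathbf g=\sum_j\xi_jg_j$ is almost surely analytic.

A Banach space $\HH$, continuously embedded in $C^2(M)$, is \emph{admissible} if, for some $R$, it contains $\cos(k\cdot x)$ and $\sin(k\cdot x)$ with norms $O(e^{R|k|})$. The spaces in Theorem A, Gevrey spaces, and $C^r(M)$ with $2\le r<\infty$ are admissible. A set is \emph{prevalent} \cite{HSY} if all translates of its complement are null for some compactly supported Borel probability measure.

\begin{thm}\label{T:main}
Let $\Lambda$ be an Axiom A set satisfying {\rm H1)} and {\rm H2)}, and let $\psi\in C^2(M)$ be positive.
\begin{itemize}
\item[I)] For every $R>0$ and $u_0\in C^2(M)$, the function $u_0+\mathbf g$ is almost surely locked.
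\item[II)] The locked functions are open, dense and prevalent in every admissible space and in $C^\infty(M)$.
\end{itemize}
\end{thm}

\section{Properties of Axiom A sets}\label{S:tools}

The letters $C,c$ denote positive constants that may change from line to line. The lemmas of this section, except the quoted Lemma \ref{L:mane}, are proved in Section \ref{S:tech}.

For two-sided sequences put
\[
\omega(z,z')=\sup\{s\ge0: z_i=z_i'\text{ for }|i|<s\}.
\]
Let $[z,z']$ agree with $z$ at negative positions and with $z'$ elsewhere. With $\sigma$ the shift, put
\[
\square_tG=G(\sigma^t[z,z'])+G(\sigma^t[z',z])-G(\sigma^tz)-G(\sigma^tz').
\]
The cylinder $[y]$ consists of the sequences showing the word $y$ from position $0$ on. For a subshift $K$, let $L_K(n)$ be its set of words of length $n$. A word of $K$ is \emph{left special} if two different letters can precede it in $K$, \emph{right special} if two can follow it, and \emph{bispecial} if both hold. The \emph{Rauzy graph} of order $n$ has one edge for each word of $L_K(n)$, running from its prefix to its suffix of length $n-1$.

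\subsection{Symbolic pieces}
A \emph{piece} consists of the following data:
\begin{itemize}
\item an analytic transversal $\Sigma$, identified with an open subset of the ball of radius $1/2$ in $\R^{d_1}$;
\item a transitive topological Markov chain $Y_0$ over a finite alphabet $\A$;
\item an injection $\pi:Y_0\to\Sigma\cap\Lambda$ conjugating $\sigma$ to the first return map $P$, where $P$ and the return time $\tau$ are analytic near $\pi(Y_0)$;
\item a projection $x$ of $\R^{d_1}$ onto some of its coordinates.
\end{itemize}
We identify a function $f$ on $\R^{d_1}$ with $f\circ\pi$. A \emph{potential} is a function $G=f\circ\pi$ with $f\in C^2$, and $\|G\|$ is the infimum of the $C^2$ norms of such $f$. For a polynomial $Q$, let $|Q|$ be its supremum on the complex ball of radius $2$.

An observable $u\in C^2(M)$ gives the potential $\hat u(\zeta)=\int_0^{\tau(\zeta)}u(\phi_t\zeta)\,dt$. Put $G_j=\hat g_j$ and $\Psi=\hat\psi$. Then $\sum_j\|G_j\|<\infty$.

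\begin{lem}\label{L:piece}
There are countably many pieces such that every minimal subset of $\Lambda$, other than a closed orbit, lies in the orbit of $\pi(Y_0)$ for one of them. For each piece there are $\theta\in(0,1)$ and a positive function $\rho$ on words with the following properties.
\begin{itemize}
\item[S1)] $C^{-1}e^{-C\omega(z,z')}\le|\pi z-\pi z'|\le C\theta^{\omega(z,z')}$.
\item[S2)] $\rho(ww')\asymp\rho(w)\rho(w')$ and $C^{-1}e^{-C|w|}\le\rho(w)\le C\theta^{|w|}$. If $n\ge1$ is the first position at which $z,z'$ differ, then $|x(z)-x(z')|\asymp\rho(z_{[0,n)})$.
\item[S3)] If $z,z'\in[w]$, $|w|\ge1$, then $\sum_t|\square_tG|\le C|w|\rho(w)\|G\|$.
\item[S4)] If $z,z'\in[w]$, then $|\square_tx|\le C\theta^t\rho(w)$ for $0\le t<|w|$. If $z,z'$ agree at all positions $\ge0$, then $|x(\sigma^tz)-x(\sigma^tz')|\le C\theta^t\rho(z_{[0,t)})$ for $t\ge1$.
\item[S5)] Let $U\subset Y_0$ be open and closed. For each polynomial $Q$ with $|Q|\le1$ and each integer $N\ge1$, there are numbers $c_j$, $j\le C_UN^{d_0}$, such that
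\[
\sum_j|c_j|\le e^{C_UN},\qquad \Big\|\sum_jc_jG_j-\one_UQ\Big\|\le C_Ue^{-N}.
\]
\end{itemize}
\end{lem}

Fix a piece, and let $F=\hat u_0+\sum_j\xi_jG_j$ be the random potential.

\subsection{The Ma\~n\'e--Conze--Guivarc'h--Bousch lemma}
Let $Y\subset Y_0$ be a transitive subshift of finite type. For an invariant probability measure $\nu$ on $Y$ put
\[
r_\nu(G)=\frac{\int G\,d\nu}{\int\Psi\,d\nu},\qquad \beta(F)=\min_\nu r_\nu(F),\qquad \bar F=F-\beta(F)\Psi.
\]
The function $\beta$ is concave and Lipschitz in the supremum norm. We use the following standard facts \cite{Bo,PS,H2}.

\begin{lem}\label{L:mane}
{\rm (i)} For the flow on $\Lambda$, and for $Y$, every invariant measure on the support of a minimizing measure is minimizing.

{\rm (ii)} After replacing $\theta$ by $\theta^{1/2}$, the following holds. There is a continuous $V$ on $Y$ such that $\tilde F=\bar F+V-V\circ\sigma$ is nonnegative and
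\[
|\tilde F(z)-\tilde F(z')|\le C_Y\|F\|\theta^{\omega(z,z')}.
\]
In particular $\tilde F$ vanishes on the support of every minimizing measure.
\end{lem}

We keep this larger $\theta$. By (i), the support of a unique minimizing measure is minimal and uniquely ergodic.

\subsection{Circuits}
A \emph{circuit} with core $w$, margin $m$ and depth $d\le m$ consists of words $a_1,\dots,a_l,b_1,\dots,b_l$ of length $m$, with $l\ge2$. We require that the suffixes of length $d$ of the $a_i$ be distinct, and that the prefixes of length $d$ of the $b_i$ be distinct. The \emph{words of the circuit} are $a_iwb_i$ and $a_iwb_{i+1}$, with indices modulo $l$; they must be admissible. A \emph{square} is a circuit with $l=2$ and $d=1$.

Choose points $z^i$ showing $a_iwb_i$, with $w$ starting at position $0$, and put
\[
\Delta(G)=\sum_{t\in\mathbb Z}\sum_{i=1}^l\big(G(\sigma^t[z^i,z^{i+1}])-G(\sigma^tz^i)\big).
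\]
This is a sum of $l-1$ expressions of the kind in S3), so
\begin{equation}\label{E:size}
|\Delta(G)|\le Cl|w|\rho(w)\|G\|.
\end{equation}
Changing the past or the future of one $z^i$ adds such an expression with common word $a_iw$ or $wb_i$. Hence another choice of the points changes $\Delta(G)$ by at most
\begin{equation}\label{E:tails}
Cl(|w|+m)\theta^m\rho(w)\|G\|.
\end{equation}

\begin{lem}\label{L:visible}
There is a constant $C_1$, depending only on the piece, with the following property. Consider a circuit of depth $d$, and let $C_1d<s\le|w|/C_1$. Suppose that $w_{[0,s)}$ has no period $\le C_1d$. Let $y$ consist of the last $d$ letters of $a_1$ followed by $w_{[0,s)}$. Then, for some coordinate $x_\iota$ of $x$,
\[
|\Delta(\one_{[y]}x_\iota)|\ge e^{-C_1d}\rho(w).
\]
\end{lem}

\subsection{Zero entropy}
\begin{lem}\label{L:entropy}
Almost surely, every minimizing measure of $F$ on $Y_0$ has zero entropy.
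\end{lem}

\subsection{Parametric cycles}
\begin{lem}\label{L:param}
Let a directed graph contain a cycle and have at most $V$ vertices and $V$ edges. Give each edge $e$ numbers $A_e,B_e\in\R$ and $\Psi_e>0$. Then
\[
b(s)=\min_{\text{cycles}}\frac{\sum(A_e+sB_e)}{\sum\Psi_e}
\]
is the minimum of at most $\exp(C\log^2(2V))$ affine functions, with $C$ absolute.
\end{lem}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

\subsection{Reduction to the main proposition}

\begin{prop}\label{P:main}
For every piece, $F$ almost surely has a periodic minimizing measure on $Y_0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T:main}]
The minimal ratio is concave in each $\xi_j$, so it is almost surely differentiable in each of them. Then all minimizing measures give the same value to $\int g_j\,d\nu/\int\psi\,d\nu$, for every $j$. The span of the $g_j$ is dense, so the minimizing measure is almost surely unique (compare \cite{Mo}). Its support is minimal. By Lemma \ref{L:piece} and Proposition \ref{P:main}, it is almost surely a closed orbit.

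Fix a closed orbit $\mathcal O\subset\Lambda$, with invariant measure $\mu_{\mathcal O}$. The functions minimized by $\mu_{\mathcal O}$ form a closed convex cone $\mathcal C\subset C^1(M)$, and its interior points are locked.

The interior is nonempty, as in \cite[Section 6]{H2}. Indeed, let $f\in C^1$ vanish on $\mathcal O$ and be positive elsewhere, and let $\int f'\,d\mu_{\mathcal O}=0$. By hyperbolicity, the integral of $f'$ along any orbit segment that stays close to $\mathcal O$ is $O(\|f'\|_{C^1})$. Hence $|\int f'd\nu|\le C\|f'\|_{C^1}\int f\,d\nu$ for every invariant $\nu$. Adding multiples of $\psi$ does not change minimizing measures, so $f$ is an interior point.

Some finite combination $g$ of the $g_j$ is therefore interior to $\mathcal C$. Every line in the direction $g$ meets $\partial\mathcal C$ at most once, so almost surely $u_0+\mathbf g\notin\partial\mathcal C$. There are countably many closed orbits, and Part I) follows.

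For Part II), openness is immediate. For suitable $R$ we have $\sum\|g_j\|_\HH<\infty$. The law of $\mathbf g$ then gives positive measure to every neighborhood of $0$, and to some compact set. With Part I), this gives density and prevalence. The same holds in $C^\infty(M)$.
\end{proof}

\subsection{Good periodic orbits}
Fix the following constants, which depend only on the piece:
\begin{itemize}
\item an integer $\kappa\ge3$ with $e^{-(\kappa-1)n}\le\theta^n\rho(w)$ whenever $|w|\le n$ and $n$ is large;
\item an integer $\kappa_1\ge3$ with $\theta^{\kappa_1/2}\le e^{-\kappa-4}$;
\item $\eta_1=5^{-30}$, and $\eta>0$ with $2\kappa_1\eta\le1$ and $6\eta<\eta_1\log(1/\theta)$.
\end{itemize}

By the argument above and S5), $F$ almost surely has a unique minimizing measure on each subshift of finite type in $Y_0$. By Lemma \ref{L:entropy}, the support $K$ of the one on $Y_0$ has zero topological entropy.

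Suppose $K$ is infinite. For large $k$, the sequences whose $k$-letter subwords all occur in $K$ form a transitive subshift of finite type $Y\supset K$ such that
\begin{equation}\label{E:Y}
\#L_Y(n)\le C_Ye^{\eta n},\qquad Y\text{ has no periodic orbit of period}\le C_1.
\end{equation}
There are countably many such $Y$. So it suffices to fix one and to prove that the minimizing measure \emph{on $Y$} is almost surely periodic. From now on $\beta$ refers to $Y$. Constants and the meaning of ``large $n$'' may depend on $Y$ and on a bound for $\|F\|$.

A periodic orbit $\gamma$ is given by a cyclic word, not necessarily primitive, of length $|\gamma|$. Write $S_\gamma G$ for the sum of $G$ along it, and $r_\gamma(G)=S_\gamma G/S_\gamma\Psi$. Its \emph{excess} is
\[
\E(\gamma)=S_\gamma\bar F=S_\gamma\tilde F\ge0.
\]
A word is \emph{$n$-good} if it occurs in a periodic orbit of $Y$ with excess at most $e^{-\kappa n}$. Let $p(n)$ be the number of $n$-good words of length $n$.

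\begin{lem}\label{L:close}
Let $n$ be large and $|v|\le3n$. If $v$ is $n$-good, then it occurs in an orbit $\gamma$ with $\kappa_1n\le|\gamma|\le e^n$ and $\E(\gamma)\le e^{-(\kappa-1)n}$. If $v$ occurs in the support of a minimizing measure, the same holds with $\E(\gamma)\le e^{-(\kappa+2)n}$.
\end{lem}

\begin{proof}
Consider the Rauzy graph of order $\kappa_1n$ of the given orbit or support. By recurrence, an edge containing $v$ lies on a simple cycle. By \eqref{E:Y} this cycle has length at most $Ce^{n/2}$. Along it, $\tilde F$ exceeds its maximum on the given orbit or support by at most $C\theta^{\kappa_1n/2}$. That maximum is at most $e^{-\kappa n}$ in the first case and is $0$ in the second. Repeat the cycle if it is shorter than $\kappa_1n$.
\end{proof}

\begin{lem}\label{L:splice}
Let $m$ be large. Consider a circuit of $n$-good words with margin $m\le|w|\le n$, and put $\varepsilon=ln\theta^m\rho(w)$. Then $|\Delta(\bar F)|\le C\varepsilon$. Moreover, there are periodic orbits $\gamma,\gamma_1,\dots,\gamma_l$, of total length at most $2le^n$ and total excess at most $C\varepsilon$, such that for every potential $G$
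\begin{equation}\label{E:splice}
S_\gamma G-\sum_iS_{\gamma_i}G=\Delta(G)+O(\varepsilon\|G\|).
\end{equation}
\end{lem}

\begin{proof}
Let $\gamma_i$ be given by Lemma \ref{L:close} for $a_iwb_i$, and read it starting at $w$. Let $\gamma=\gamma_1\cdots\gamma_l$. It lies in $Y$ because $w$ is long. Cut the sums at the midpoints of the blocks. Then S1) and \eqref{E:tails} give \eqref{E:splice}.

Since $\E(\gamma)\ge0$ and $\sum\E(\gamma_i)\le\varepsilon$, we get $\Delta(\bar F)\ge-C\varepsilon$. Now use the words $a_iwb_{i+1}$ instead, and concatenate their orbits in reverse order. This gives $-\Delta(\bar F)\ge-C\varepsilon$. The bound for $\E(\gamma)$ follows from \eqref{E:splice}.
\end{proof}

Let $m(n)\le n$ be nondecreasing and unbounded. Call $F$ \emph{$m$-square-free} if, for all large $n$, no square with margin $m(n)$ and $m(n)\le|w|\le n$ consists of $n$-good words. Put $p^*(n)=\max_{n'\le n}p(n')$.

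\begin{lem}\label{L:count}
If $F$ is $m$-square-free, then $p^*(n)\le C_Fn\,p^*(m(n))^4$.
\end{lem}

\begin{proof}
Write $m=m(n)$. Let $v$ be a word of length $n$ with two $(n+1)$-good extensions by one letter on the left. Choose $a,a'$ of length $m$, with different last letters, such that $av$ and $a'v$ are $n$-good.

Then $v$ is determined by $a$, $a'$, its first $m$ letters and its last $m$ letters. Indeed, the longest common prefix of two different words with the same data would be the core of a square. All four data are $m$-good. So $p(n+1)\le p(n)+|\A|p(m)^4$, and we sum over $n$.
\end{proof}

\subsection{Flatness of the minimal average}

\begin{lem}\label{L:first}
Almost surely $F$ is $\lceil\eta_1n\rceil$-square-free.
\end{lem}

\begin{proof}
Let $m=\lceil\eta_1n\rceil$. For large $n$ there are at most $e^{6\eta n}$ squares to consider. Fix one, together with its functional $\Delta$. By Lemma \ref{L:splice} and Borel--Cantelli, it suffices to prove
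\begin{equation}\label{E:prob}
\mathbb P\big(|\Delta(F)-\beta(F)\Delta(\Psi)|\le n^2\theta^m\rho(w)\big)\le n^C\theta^m.
\end{equation}
By \eqref{E:Y}, all words of $Y$ of some fixed length have no period $\le C_1$. So Lemma \ref{L:visible} gives $G^*$, from a fixed finite set, with $|\Delta(G^*)|\ge e^{-C_1}\rho(w)$.

Let $c'>0$ be small. If $|\Delta(\Psi)|\le c'\rho(w)$, approximate $G^*$ by S5), with $N=\lceil2\log n\rceil$. Otherwise approximate the constant $1$ in the same way. Call the approximation $G=\sum c_jG_j$. Then $\sum|c_j|\le n^C$, and by \eqref{E:size} the approximation changes $\Delta$ by $O(\rho(w)/n)$.

The function
\[
s\mapsto\Delta(F+sG)-\beta(F+sG)\Delta(\Psi)
\]
is monotone, with slope at least $c\rho(w)$ in absolute value. In the first case this is because $\beta$ is Lipschitz and $c'$ is small. In the second it is because $G\ge1/2$, so that $\beta$ increases at a definite rate, while $\Delta(1)=0$. Condition on the component of $(\xi_j)$ orthogonal to $(c_j)$ to obtain \eqref{E:prob}.
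\end{proof}

Call $F$ \emph{$h$-flat} if the following holds for all large $n$ and all $j\le n^{d_0+1}$: on $|s|\le e^{-h(n)}$, the function $s\mapsto\beta(F+sG_j)$ is within $e^{-n}$ of an affine function.

\begin{lem}\label{L:flat}
Let $(\Pi(n),h(n))$ be either $(\exp(n^{1/30}),n^{1/12})$ or $(n+1,\log^4n)$. Almost surely the following implication holds: if $p(n)\le\Pi(n)^B$ for some $B$ and all $n\ge1$, then $F$ is $h$-flat.
\end{lem}

\begin{proof}
Fix an integer $B$ and an index $j$ with $G_j\ne0$. Freeze all Gaussian variables except $\xi_j=s$, and write $F_s$ for the potential. Let $I_0$ be the interval where $\|F_s\|\le B$. Let $\mathcal S\subset I_0$ be the set where also $p\le\Pi^B$.

Call an interval \emph{$n$-affine} if $\beta(F_s)$ is within $e^{-n}$ of an affine function on it. Since $|I_0|\,\|G_j\|\le2B$, every subinterval of $I_0$ of length at most $ce^{-n}|I_0|$ is $n$-affine. All constants below are independent of $j$ and of the frozen variables.

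\smallskip
\noindent{\bf Claim.} {\it If $n$ is large and $I\subset I_0$ is $n$-affine, then $I\cap\mathcal S$ is covered by at most $Cn\exp(C\log^2\Pi(n))$ subintervals that are $2n$-affine.}

\smallskip
Divide $I$ into two end intervals of length $ce^{-2n}|I|$ and $O(n)$ intervals $I'$ with $|I'|\le\operatorname{dist}(I',\partial I)$. The end intervals are $2n$-affine. Suppose $I'$ contains a point $s_*\in\mathcal S$, and put $n'=\lfloor n/(\kappa+2)\rfloor$.

Let $s\in I'$, and let $v$ be a word of length $n'$ in the support of a minimizing measure of $F_s$. Lemma \ref{L:close} gives an orbit $\gamma$ containing $v$, with $|\gamma|\le e^{n'}$ and with excess at most $e^{-(\kappa+2)n'}$ for $F_s$. Let $A$ be the affine approximation on $I$. The affine function $t\mapsto r_\gamma(F_t)-A(t)$ is at least $-e^{-n}$ on $I$, and at most $Ce^{-(\kappa+2)n'}$ at $s$. Since $2s-s_*\in I$, it is at most $Ce^{-(\kappa+2)n'}$ at $s_*$. Hence $v$ is $n'$-good for $F_{s_*}$.

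Consider the subgraph of the Rauzy graph of $Y$ of order $\ell=Cn$ formed by the edges whose subwords of length $n'$ are all $n'$-good for $F_{s_*}$. It has at most $\Pi(n)^C$ edges. Weight each edge by the values of $F_s$ and $\Psi$ at a point showing that word centered at the origin.

Cycles of this graph are periodic orbits of $Y$. For $s\in I'$, a minimizing measure of $F_s$ is a circulation on it, hence a positive combination of cycles. So the minimal cycle ratio differs from $\beta(F_s)$ by at most $C\theta^{\ell/2}\le e^{-2n}$ on $I'$. Lemma \ref{L:param} proves the claim.

\smallskip
Start at a fixed large $n$ and apply the claim repeatedly. We find that $\mathcal S$ is covered by $M_n$ intervals that are $n$-affine, with $\log M_n\le Cn^{1/15}$ in the first case and $\log M_n\le C\log^3n$ in the second.

The flatness condition for $(n,j)$ can fail at $s\in\mathcal S$ only within $e^{-h(n)}$ of an endpoint of one of these intervals. This has probability at most $4M_ne^{-h(n)}$. Sum over $j\le n^{d_0+1}$ and over $n$, and apply Borel--Cantelli.
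\end{proof}

From now on, $\mu$ is the unique minimizing measure on $Y$ and $K$ is its support.

\begin{lem}\label{L:exact}
Let $F$ be $h$-flat, with $h$ as in Lemma \ref{L:flat}, and let $U\subset Y_0$ be open and closed. There is $c>0$ such that the following hold for all large $n$ and all $G=\one_UQ$ with $Q$ a polynomial.
\begin{itemize}
\item[(a)] If all subwords of length $n$ of a periodic orbit $\gamma$ occur in $K$, then
\[
|r_\gamma(G)-r_\mu(G)|\le e^{-cn}|Q|.
\]
\item[(b)] For a circuit of $n$-good words with $h(n)/c\le m\le|w|\le n$,
\[
|\Delta(G)|\le le^{-cm}|Q|\rho(w).
\]
\end{itemize}
\end{lem}

\begin{proof}
We may assume $|Q|\le1$. For every invariant $\nu$ we have $r_\nu(F)+sr_\nu(G_j)\ge\beta(F+sG_j)$. Take $s=\pm e^{-h(n)}$, and compare the result with the case $\nu=\mu$. Flatness gives
\begin{equation}\label{E:exact}
|r_\nu(G_j)-r_\mu(G_j)|\le e^{h(n)}\big(r_\nu(F)-\beta(F)+4e^{-n}\big),\qquad j\le n^{d_0+1}.
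\end{equation}

In (a), $\tilde F\le C\theta^{n/2}$ along $\gamma$. Combine \eqref{E:exact} with S5), taking $N$ to be a small multiple of $n$.

In (b), apply \eqref{E:exact}, with $2\kappa n$ in place of $n$, to the orbits of Lemma \ref{L:splice}. This gives
\[
|\Delta(G_j)-r_\mu(G_j)\Delta(\Psi)|\le Ce^{Ch(n)}\varepsilon.
\]
By S5) and \eqref{E:size}, for $N\le n$,
\[
|\Delta(G)-r_\mu(G)\Delta(\Psi)|\le Cln\rho(w)\big(e^{-N}+e^{Ch(n)+CN}\theta^m\big).
\]
Take $N$ to be a small multiple of $m$. The case $G=1$, where $\Delta(G)=0$, bounds $\Delta(\Psi)$. Assertion (b) follows.
\end{proof}

\begin{prop}\label{P:boot}
Almost surely $F$ is $\log^4n$-flat and $\lceil\log^5n\rceil$-square-free, and $p(n)\le n\log^Cn$ for large $n$.
\end{prop}

\begin{proof}
By Lemmas \ref{L:first} and \ref{L:count},
\[
\log p^*(n)\le C+\log n+4\log p^*(\lceil\eta_1n\rceil).
\]
Since $4\eta_1^{1/30}<1$, this gives $\log p^*(n)\le Cn^{1/30}$. So $F$ is $n^{1/12}$-flat.

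As in the proof of Lemma \ref{L:first}, every square with a long core has $|\Delta(G^*)|\ge e^{-C_1}\rho(w)$ for some $G^*$ in a fixed finite set. By Lemma \ref{L:exact}(b), $F$ is $\lceil n^{1/10}\rceil$-square-free. Lemma \ref{L:count} now gives $\log p^*(n)\le C\log(n+1)$.

So $F$ is $\log^4n$-flat. The same argument shows that it is $\lceil\log^5n\rceil$-square-free, and a last use of Lemma \ref{L:count} gives the bound on $p$.
\end{proof}

\subsection{Words of the minimizing set}
The rest of the proof is deterministic. Fix $F$ as in Proposition \ref{P:boot}, and suppose that the minimal set $K$ is infinite. Constants may now depend on $F$. By Lemma \ref{L:close}, words of $K$ of length at most $3n$ are $n$-good. In particular $\#L_K(n)\le n\log^Cn$ for large $n$.

\begin{lem}\label{L:period}
For large $n$, every period of a word of $L_K(n)$ is at least $n/(C\log n)$.
\end{lem}

\begin{proof}
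First, there is $\zeta\in K$ such that $\zeta_0\zeta_1\cdots$ does not begin with a cube. This is a known fact (compare \cite{MRS}); here is a proof.

Suppose not. By compactness, the least period of an initial cube is bounded on $K$. Let it take its maximum $T$ at $z$, and let $T'\le T$ be its value at $\sigma^Tz$. These two points share their first $2T$ letters. Suppose $T'<T$. If $3T'\le2T$, then $z$ begins with a cube of period $T'$. Otherwise the Fine--Wilf theorem shows that $z$ begins with a cube of period $\gcd(T,T')$. Both are impossible, so $T'=T$. Iterating, the future of $z$ is periodic, a contradiction.

Now suppose a word of $L_K(2n)$ has period $T\le n/3$. Let $\gamma$ be the corresponding periodic point. All its subwords of length $n$ occur in $K$. Put
\[
Q=\prod_{t=1}^T|\,\cdot-\pi\sigma^t\gamma|^2.
\]
Then $|Q|\le e^{CT}$ and $r_\gamma(Q)=0$.

Two occurrences of $\zeta_{[0,s)}$ are more than $s/3$ apart, since otherwise $\zeta$ begins with a cube. So this word occurs at most $3T/s$ times in a period of $\gamma$, and not at all if $s\ge3T$. Summing over $s$ and using S1), we get $Q\ge e^{-CT\log2T}$ on the cylinder of $\zeta_{[0,n)}$.

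Let $\gamma'$ be a simple cycle through this word in the Rauzy graph of $K$ of order $n$. Then $r_{\gamma'}(Q)\ge cn^{-2}e^{-CT\log2T}$. By Lemma \ref{L:exact}(a), $r_{\gamma'}(Q)\le2e^{-cn+CT}$. Hence $n\le CT\log2T$.
\end{proof}

\begin{lem}\label{L:few}
The bispecial words of $K$ have $o(\log\log\log n)$ different lengths in the interval $[n-\sqrt n,n+\sqrt n]$.
\end{lem}

\begin{proof}
Let $S(n)$ be the number of words of length $n$ that are prefixes of left special words of length $\lceil3n/2\rceil$. Put $m=\lceil\log^5n\rceil$. For each such word choose left extensions $a,a'$ of the longer word, of length $m$ and with different last letters. Since $F$ is square-free, the word is determined by $a$, $a'$ and its own prefix $v$ of length $2m^2$. There are at most $S(2m^2)$ choices of $v$.

Fix $v$. Its extensions by $m$ letters on the left are the leaves of a tree. The branch points of this tree are the words $y$ with $|y|<m$ and $yv$ left special. The prefix of length $m^2$ of $yv$ is one of $S(m^2)$ words, and it determines $y$. Indeed, two different $y$ with the same prefix have different lengths. Then $v_{[0,m^2-m)}$ has a period less than $m$, contrary to Lemma \ref{L:period}. Thus
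\[
S(n)\le S(2m^2)\big(1+|\A|S(m^2)\big)^2.
\]
With $S^*(n)=\max_{n'\le n}S(n')$, this gives $S^*(n)\le CS^*(\log^{11}n)^3$. Iterate four times and use the polynomial bound on $\#L_K$. We obtain
\[
S(n)\le(\log\log\log\log n)^C.
\]
The same bound holds for suffixes of right special words.

A bispecial word with length in the given interval has a prefix and a suffix of length $\lfloor3n/5\rfloor$. There are $o(\log\log\log n)$ possibilities for this pair. The two words overlap in more than $n/6$ letters. If the same pair occurred for two different lengths, the longer overlap would have a period at most $2\sqrt n$. This contradicts Lemma \ref{L:period}.
\end{proof}

The next lemma replaces bump functions. It is proved in Section \ref{S:peak}. Write $\omega(z,K)=\sup_{z'\in K}\omega(z,z')$.

\begin{lem}\label{L:peak}
Let $y$ be a word of large length $s$, and let $H=\exp(\log^Cs)$. There are a polynomial $Q$ and a potential $E$, with $|Q|\le e^H$ and $\|E\|\le e^{-s}$, such that $Q=\one_{[y]}+E$ at every point $z$ with $\omega(z,K)\ge H$.
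\end{lem}

\subsection{Proof of the main proposition}

\begin{lem}\label{L:reduce}
Let $n$ be large. For every function $\varphi$ on $L_K(n)$ there is a function $\varphi'$ on $L_K(n-1)$ with the following property: $S_\gamma\varphi=S_\gamma\varphi'$ for every periodic orbit $\gamma$ whose subwords of length $n+\lceil n^{1/4}\rceil$ occur in $K$.
\end{lem}

\begin{proof}
Let $C_2$ be a large constant. Put
\[
t_0=\lceil\log^5n\rceil,\qquad t_{i+1}=\lceil\exp(\log^{C_2}t_i)\rceil.
\]
Then $\log\log t_i\le(2C_2)^i\log\log t_0$. So $t_i=n^{o(1)}$ as long as $i=o(\log\log\log n)$. By Lemma \ref{L:few} we can choose consecutive terms $d=t_i$ and $d^+=t_{i+1}=n^{o(1)}$ such that
\begin{equation}\label{E:gap}
\text{no bispecial word has a length }\ell\text{ with }d<|\ell-n|\le d^+.
\end{equation}
Put $d'=2d+1$. For a word $w$ and $k\ge1$, let $\Gamma_k(w)$ be the bipartite graph that joins words $a$ and $b$ of length $k$ when $awb$ occurs in $K$.

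\smallskip
\noindent{\bf Claim.} {\it If $n-d\le|w|\le n$, then $\Gamma_{d'}(w)$ is a forest.}

\smallskip
Suppose it has a simple cycle $b_1,a_1,b_2,a_2,\dots,b_l,a_l$. Realize each edge by a point of $K$, and put $m=d^+-d'$. The two points with the same $a_i$ agree on the $m$ letters before $w$. Otherwise their maximal common word around $w$ would be bispecial, with length in $(n+d,n+d^+]$, contrary to \eqref{E:gap}. In the same way, the two points with the same $b_i$ agree on the $m$ letters after $w$.

We obtain a circuit of words of $K$ with depth $d'$, margin $m$, and $l\le|\A|^{d'}$. Define $\Delta$ using points $z^i\in K$. Every point that enters $\Delta$ then has $\omega(\cdot,K)\ge n/5$.

By Lemma \ref{L:period}, Lemma \ref{L:visible} applies with $s=d'^2$. It gives a word $y$ of length $d'+d'^2$ with
\[
|\Delta(\one_{[y]}x_\iota)|\ge e^{-C_1d'}\rho(w).
\]
Take $Q,E,H$ from Lemma \ref{L:peak}. We have $H\le\exp(\log^Cd)$, with $C$ independent of $C_2$. If $C_2$ is large, then $H<n/5$. Lemma \ref{L:exact}(b) and \eqref{E:size} give
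\[
|\Delta(\one_{[y]}x_\iota)|\le|\Delta(Qx_\iota)|+|\Delta(Ex_\iota)|\le Cl\big(e^{H-cm}+ne^{-d'^2}\big)\rho(w).
\]
For large $C_2$ we have $cm\ge H+d'^2$, and $\log n\le d$. The two estimates contradict each other, and the claim follows.

\smallskip
Write each word of $L_K(n+2d')$ as $awb$, with $|a|=|b|=2d'+1$. Evaluate $\varphi$ on its central $n$ letters, which we call the \emph{window}. For fixed $w$, this makes $\varphi$ a function on the edges of $\Gamma_{2d'+1}(w)$. We show that its alternating sum along every simple cycle is zero.

Let $w'$ be the longest extension of $w$ common to all edges of the cycle. It is bispecial. If $w'$ reaches an end of the window, then along the cycle $\varphi$ depends on $a$ alone or on $b$ alone, and the sum vanishes.

Otherwise $n-2d'-2\le|w'|<n$, so $|w'|\ge n-d$ by \eqref{E:gap}. The cycle then projects to a closed walk in $\Gamma_{d'}(w')$, and $\varphi$ depends only on the projected edge. A closed walk in a forest crosses each edge equally often in both directions. So the sum vanishes again.

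It follows that $\varphi=\varphi_1(aw)+\varphi_2(wb)$. Both $aw$ and $wb$ have length $n-1$, and we take $\varphi'=\varphi_1+\varphi_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:main}]
Fix $n_0$ such that Lemma \ref{L:reduce} holds for all $n>n_0$. By Lemma \ref{L:few}, there are arbitrarily large $n$ such that no bispecial word has length in $[n-1,\ell]$, where $\ell=n+\lceil n^{1/4}\rceil$.

Since $K$ is infinite, it has a right special word $v$ of length $\ell-1$. Let $e,e'$ be two letters that can follow $v$, and let $v_0$ be its suffix of length $n-1$. The suffixes of $v$ of length at least $n-1$ are right special, so they are not left special. Hence $v$ is the only word of $L_K(\ell-1)$ that ends in $v_0$.

In the Rauzy graph of $K$ of order $\ell$, take simple cycles $\gamma$ through $ve$ and $\gamma'$ through $ve'$. The word $v_0e$ occurs in $\gamma$ but not in $\gamma'$. Apply Lemma \ref{L:reduce} repeatedly to its indicator function. We find that some word $y\in L_K(n_0)$ has different frequencies in $\gamma$ and $\gamma'$. Both lengths are at most $\ell^2$, so these frequencies differ by at least $\ell^{-4}$.

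But the frequency of $y$ in $\gamma$ equals $r_\gamma(\one_{[y]})/r_\gamma(1)$. There are finitely many $y$, so by Lemma \ref{L:exact}(a) the two frequencies differ by $O(e^{-c\ell})$. This contradiction shows that $K$ is finite.
\end{proof}

\section{Proofs of technical lemmas}\label{S:tech}

\subsection{Proof of Lemma \ref{L:piece}}
Let $K\subset\Lambda$ be minimal and not a closed orbit. Minimal sets of Axiom A flows are one-dimensional \cite{Bw}, so $K$ meets small transversals in totally disconnected sets. Choose an open subset $\Sigma$ of a small analytic transversal with $K\cap\Sigma=K\cap\overline\Sigma\ne\emptyset$. By minimality, $P$ and $\tau$ are defined and analytic near $K\cap\Sigma$, which is a hyperbolic set of $P$.

Partition $K\cap\Sigma$ into small compact sets with disjoint neighborhoods. Let $Y_0$ consist of the sequences whose $k$-letter subwords occur in itineraries of $K\cap\Sigma$. For large $k$, shadowing defines $\pi$, and the shadowing orbits stay in the prescribed neighborhoods (compare \cite{An}). This gives injectivity and S1). The image lies in $\Lambda$ by local maximality. Recode $Y_0$ as a Markov chain.

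Every orbit that stays close enough to $K$ has its itinerary in $Y_0$, so by expansiveness it meets $\pi(Y_0)$. Now consider the finite unions of sets from a countable base of $M$. For each union whose maximal invariant set lies in a piece, select one such piece. This gives the countable family.

In case H2b), choose the chart so that the fibers of $x$ are the plaques of the foliation. In case H2a), let them be any transversals to the unstable direction. In both cases $x$ is bi-Lipschitz on local unstable manifolds.

\smallskip
\noindent{\it Proof of S2).}
For $z\in[w]$ and $n=|w|$, put $\rho(w)=|\det DP^n|_{E^u}|^{-1/\dim E^u}$, evaluated at $\pi z$. By bounded distortion, the choice of $z$ matters only up to a bounded factor. By H1), $DP^n$ multiplies the length of every unstable vector by a factor comparable to $1/\rho(w)$.

The difference $\delta_t$ of two orbits on a common local stable or unstable manifold satisfies $\delta_{t+1}=DP\,\delta_t+O(|\delta_t|^2)$, and $\sum|\delta_t|$ is bounded. Gronwall's inequality therefore transfers the bounds on $DP^n$ to $\delta_t$. This gives S2). By H2), it also gives
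\begin{equation}\label{E:stable}
|\pi\sigma^tz-\pi\sigma^tz'|\le Ce^{-\alpha t}\rho(z_{[0,t)})
\end{equation}
when $z,z'$ agree at all positions $\ge0$. Here $\alpha>0$ in case a), and $\alpha=0$ in case b).

\smallskip
\noindent{\it Proof of S3) and S4).}
Let $z,z'\in[w]$ and $n=|w|$. At a time $0\le t<n$, the four orbits form a quadrilateral. Its unstable sides are $O(\rho(w_{[t,n)}))$, and its stable sides are $O(e^{-\alpha t}\rho(w_{[0,t)}))$. Put $e_t=\square_t\pi$. For a $C^2$ map $f$, Taylor's formula gives
\[
\square_tf=Df(\pi\sigma^tz)\,e_t+O\big(\|f\|_{C^2}\,e^{-\alpha t}\rho(w)\big).
\]
In particular $e_{t+1}=DP\,e_t+O(e^{-\alpha t}\rho(w))$. Also $|e_0|\le C\rho(w)$ and $|e_n|\le Ce^{-\alpha n}\rho(w)$.

Solve for the stable component forward from time $0$, and for the unstable component backward from time $n$. We get $|e_t|\le Ce^{-\alpha't}\rho(w)$, where $\alpha'\ge0$ is positive if $\alpha$ is. Outside $[0,n)$, the terms $\square_tG$ decay geometrically from the size $\rho(w)\|G\|$. This proves S3).

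In case a), S4) follows from the bound on $e_t$ and from \eqref{E:stable}, after increasing $\theta$. In case b), $x(z)$ depends only on the future of $z$, so both quantities in S4) vanish.

\smallskip
\noindent{\it Proof of S5).}
Given a compact set and a neighborhood of it, there are cutoff functions $\chi_N$ with $|\partial^\lambda\chi_N|\le C(CN)^{|\lambda|}$ for $|\lambda|\le N$. Bounds of this form are preserved by products and by composition with fixed analytic maps \cite[Sections 1.4 and 8.4]{Ho}.

In a short flow box over $\Sigma$, put
\[
f_N(\phi_t\zeta)=\chi_N(\zeta)\chi'_N(t)Q(\zeta).
\]
Here $\chi_N=1$ near $\pi(U)$ and $\chi_N=0$ near $\pi(Y_0\setminus U)$. The time cutoff $\chi_N'$ has integral $1$ and is supported in a fixed short interval of positive times. Then $\hat f_N=\one_UQ$.

Extend $f_N$ to the torus $(\R/2\pi\mathbb Z)^{d_0}$, using an analytic tubular retraction and one more cutoff. Its Fourier coefficients are $O((CN/|k|)^N)$, and they are bounded. Truncation at $|k|\le C'N$ therefore changes $f_N$ by $O(e^{-N})$ in $C^2$. The truncated series is a combination of $O(N^{d_0})$ of the first $g_j$, with coefficients $O(e^{(R+1)C'N})$. \qed

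\subsection{Proof of Lemma \ref{L:visible}}
Put $n=|w|$, and consider the terms of the vector $\Delta(\one_{[y]}x)$ one time $t$ at a time. The constants $C$ do not depend on $C_1$. For $t\le n-|y|$, the indicator has the same value at $\sigma^t[z^i,z^{i+1}]$ and at $\sigma^tz^i$.

At $t=-d$ it is nonzero only for $i=1$. The two points first differ at a position in $[n,n+d)$. By S2), this term has size at least $e^{-Cd}\rho(w)$.

If $0<|t+d|\le C_1d$, an occurrence of $y$ at $t$ would give $w_{[0,s)}$ the period $|t+d|$. So these terms vanish. The remaining terms are bounded as follows.
\begin{itemize}
\item For $t<-C_1d$, S2) gives the bound $Cl\theta^{|t|}\rho(w)$.
\item For $(C_1-1)d<t\le n-|y|$, the indicator is common to all $2l$ points. The term is a sum of expressions $\square_tx$, so S4) gives the bound $Cl\theta^t\rho(w)$.
\item For $t>n-|y|$, pair $[z^i,z^{i+1}]$ with $z^{i+1}$, which has the same future. Then S4) gives the bound $Cl\theta^te^{C|y|}\rho(w)$.
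\end{itemize}
We have $l\le|\A|^d$, $|y|\le2s$ and $n\ge C_1s$. So the term at $t=-d$ dominates when $C_1$ is large. \qed

\subsection{Proof of Lemma \ref{L:entropy}}
Choose $q\ge2$ with $\theta^{((q-1)^2-1)/2}|\A|^{2q}\le e^{-2}$. Let $\delta>0$ be small, depending only on the piece. For an integer $s_0\ge2$, put
\[
B=\lceil8s_0q^2/\delta\rceil,\qquad k=\lceil\epsilon n\rceil,\qquad k'=Bk,
\]
where $\epsilon=\epsilon(s_0)<1/(2B)$ is chosen below.

Fix an infinite left continuation and an infinite right continuation of each word of $Y_0$. Let $a_1,\dots,a_q,b_1,\dots,b_q$ be words of length $n$ such that every $a_ib_j$ is admissible. Let $z^{ij}$ be the continued sequence, with $b_j$ starting at position $0$. Call these words a \emph{grid} if the following holds for each $(i,j)$: among the numbers
\begin{equation}\label{E:grid}
\omega(z^{ij},\sigma^tz^{i'j'}),\qquad |t|\le k',\quad(i',j',t)\ne(i,j,0),
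\end{equation}
those that are at least $s_0$ have sum at most $\delta k'$. The lemma follows from two claims and the ergodic decomposition.

\smallskip
\noindent{\bf Claim 1.} {\it Almost surely, for every $s_0$ and all large $n$, no grid has all its words $a_ib_j$ in the support of a minimizing measure.}

\smallskip
Fix a grid. For $i,j<q$ put
\[
\Delta_{ij}(G)=\sum_t\big(G(\sigma^tz^{ij})-G(\sigma^tz^{iq})-G(\sigma^tz^{qj})+G(\sigma^tz^{qq})\big).
\]
The term of time $t$ is $O(\theta^{|t|}\|G\|)$. Suppose the words lie in such a support. Then $\tilde F\le C\theta^{n/2}$ at the points with $|t|\le n/2$, so
\begin{equation}\label{E:gridsmall}
|\Delta_{ij}(F)-\beta(F)\Delta_{ij}(\Psi)|=|\Delta_{ij}(\tilde F)|\le Cn\theta^{n/2}.
\end{equation}

Let $U=\{z:\omega(z,z^{ij})\ge s_0\}$. For each point $z=\sigma^tz^{i'j'}$ in \eqref{E:grid} that lies in $U$, take an affine function equal to $0$ at $\pi z$ and to $1$ at $\pi z^{ij}$. By S1) its norm can be taken to be at most $e^{C\omega(z,z^{ij})}$. The product $Q$ of these functions has $|Q|\le e^{C\delta k'}$, with $C$ depending only on the piece. Moreover
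\[
\Delta_{i'j'}(\one_UQ)=\one_{\{(i',j')=(i,j)\}}+O(e^{C\delta k'}\theta^{k'}).
\]
Apply S5) with $N=k'$. If $\delta$ is small, all errors tend to zero. So the linear map from $(\xi_j)\in\ell^2$ to the vector $(\Delta_{ij})$ has a right inverse of norm at most $e^{C(s_0)k'}$. Hence the Gaussian vector $(\Delta_{ij}(F))$ has density at most $e^{C'(s_0)k'}$.

For large $n$, \eqref{E:gridsmall} places this vector within $n^2\theta^{n/2}$ of a deterministic segment of length $O(n)$. That set has volume at most $n^C\theta^{n((q-1)^2-1)/2}$. There are at most $|\A|^{2qn}$ grids, so the total probability is at most $n^Ce^{C'(s_0)k'-2n}$. Choose $\epsilon$ with $C'(s_0)B\epsilon<1$ and apply Borel--Cantelli.

\smallskip
\noindent{\bf Claim 2.} {\it If $\nu$ is ergodic with entropy $h>0$, then for some $s_0$ and all large $n$ there is a grid whose words lie in the support of $\nu$.}

\smallskip
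For $t\ge1$, let $\omega_t^+(z)$ be the length of the common prefix of $z_0z_1\cdots$ and $z_{-t}z_{-t+1}\cdots$. Let $\omega_t^-(z)$ be the length of the common suffix of $\cdots z_{-2}z_{-1}$ and $\cdots z_{t-2}z_{t-1}$.

Let $\mathcal G$ be the set where, for all $s\ge s_0-1$, both $\nu(z_{[0,s)}\mid z_{(-\infty,0)})$ and $\nu(z_{[-s,0)}\mid z_{[0,\infty)})$ are at most $e^{-hs/2}$. By the ergodic theorem, $\nu(\mathcal G)\to1$ as $s_0\to\infty$. Given the past, the event $\omega_t^+\ge s$ determines $z_{[0,s)}$, and symmetrically for $\omega_t^-$. Hence
\[
\nu(\mathcal G\cap\{\omega_t^\pm\ge s\})\le e^{-hs/2}\qquad(s\ge s_0-1).
\]
By Markov's inequality we can fix $s_0$ so that, for every $k'$, the following hold with probability at least $1/2$, for both signs:
\begin{equation}\label{E:returns}
\omega_t^\pm<t\quad(s_0\le t\le k'),\qquad
\sum_{s_0\le t\le k'}(\omega_t^\pm+1)\one_{\{\omega_t^\pm+1\ge s_0\}}\le\frac{\delta k'}{4q^2}.
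\end{equation}
These conditions depend only on $a=z_{[-n,0)}$ and $b=z_{[0,n)}$.

Join $a$ to $b$ if \eqref{E:returns} holds, if $0<\nu[ab]\le e^{o(n)}\nu[a]\nu[b]$, and if the $\lfloor k/2\rfloor$ letters on each side of the origin form words of measure at most $e^{-hk/4}$. By the Shannon--McMillan--Breiman theorem, for a suitable $o(n)$ these edges have $\nu$-measure at least $1/3$. So they have product measure at least $e^{-o(n)}$.

Sample $a_1,\dots,a_q,b_1,\dots,b_q$ independently. By two applications of Jensen's inequality, all $q^2$ pairs are edges with probability at least $e^{-o(n)}$.

Discard the samples in which the prefix of length $\lfloor k/2\rfloor$ of some $b_j$ occurs in another $b_{j'}$ at a position less than $s_0$. Discard also the symmetric event for the $a_i$. Among the samples in which all pairs are edges, this removes probability $O(e^{-hk/4})$. So some sample remains, and we check that it is a grid.

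For $s_0\le t\le k'$, the first condition in \eqref{E:returns} gives
\[
\omega(z^{ij},\sigma^{-t}z^{i'j'})\le\omega_t^+(z^{i'j}),\qquad
\omega(z^{ij},\sigma^{t}z^{i'j'})\le\omega_t^-(z^{ij'})+1.
\]
So these times contribute at most $\delta k'/2$.

For $|t|<s_0$, each number in \eqref{E:grid} is at most $k$. If $(i',j')\ne(i,j)$, this is because of the discarded events. If $(i',j')=(i,j)$, a larger value would make $z^{ij}$ periodic on $[-k,k]$ with period $|t|$, contrary to \eqref{E:returns}. These times contribute at most $2s_0q^2k\le\delta k'/2$. \qed

\subsection{Proof of Lemma \ref{L:param}}
We adapt the halving argument of Gusfield \cite{Gu}; see also \cite{GR}. Give the edge $e$ the cost $A_e+sB_e-b(s)\Psi_e$. The function $b$ is concave. So the difference between the costs of two walks is a convex or a concave function of $s$.

Among finitely many walks, prefer the cheapest, and break ties by a fixed order. The preference between two given walks changes at most twice as $s$ increases. Thus the sequence of preferred walks contains no alternation $\gamma,\gamma',\gamma,\gamma'$. Among $m$ walks it therefore has at most $2m-1$ terms, by the Davenport--Schinzel bound.

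Let $W(\ell)$ be the least number with the following property. For any two vertices, some set of $W(\ell)$ walks contains, for every $s$, a cheapest nonempty walk of length at most $\ell$ between them, if one exists. Then $W(1)\le V$.

A walk of length at most $2\ell$ either has length at most $\ell$ or is a concatenation of two such walks. For each middle vertex, at most $4W(\ell)$ pairs of walks are preferred for some $s$. Hence $W(2\ell)\le(4V+1)W(\ell)$.

Take $\ell$ to be a power of two in $[V,2V]$. Closed walks have nonnegative cost, and for each $s$ some simple cycle has cost zero. So $VW(\ell)$ closed walks suffice to realize $b(s)$ for all $s$. \qed

\subsection{Proof of Lemma \ref{L:peak}}\label{S:peak}
We first bound the local complexity of $K$. Let $v$ be a word of $K$ of odd length, with least period $T$. For each word of $L_K(2\ell+1)$ with center $v$, choose a point $z\in K$ showing it at $[-\ell,\ell]$. The words $z_{[-\ell-i,\ell+T-i]}$, $0\le i<T$, are all distinct, because two occurrences of $v$ are at least $T$ apart. So there are at most $\#L_K(2\ell+T+1)/T$ words with center $v$. If $\ell\le C|v|$, this is at most $C\log^C(\ell+2)$, by Lemma \ref{L:period}.

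\smallskip
\noindent{\it Step 1: a peak at one point.}
Fix $z^0\in K\cap[y]$ and put $r=|\,\cdot-\pi z^0|^2$, so that $0\le r\le1$ on $K$. By S1), $r\ge e^{-s_*}$ on $K\setminus[y]$, where $s_*=Cs$. By S1) and the bound above, for $1\le t\le s_*$ every subset of $r(K)\cap[0,e^{-t}]$ has an $e^{-3t}$-net of at most $\lambda=\log^Cs$ points.

Put $t_j=(1+1/(4\lambda))^j$, and let $J$ be the first index with $t_J\ge s_*$. Then $J\le C\lambda\log s$. Define
\[
\mathcal B_0=r(K)\cap[e^{-1},1],\qquad \mathcal B_j=r(K)\cap[e^{-t_j},e^{-t_{j-1}}]\quad(1\le j\le J).
\]
Let $R_0=(1-r)^3$. For $j\ge1$ let $R_j=\prod_\xi(1-r/\xi)^2$, where $\xi$ runs over an $e^{-3t_{j-1}}$-net of $\mathcal B_j$.

On $\mathcal B_j$, one factor of $R_j$ is at most $e^{-3t_{j-1}}$, and the product of the others is at most $e^{t_{j-1}/2}$. Hence, for every $j\ge0$,
\[
R_j\le e^{-1}\text{ on }\mathcal B_j,\qquad R_j\le1\text{ on }[0,e^{-t_j}],\qquad 0\le R_j\le e^{4\lambda s_*}\text{ on }[0,1].
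\]
Let $B=\lceil10\lambda s_*\rceil$ and
\[
Q_{z^0}=\prod_{j=0}^JR_j^{\,sB^{J-j}}.
\]
On $\mathcal B_j$, the factor of index $j$ outweighs all later factors, and the earlier ones are at most $1$. So $0\le Q_{z^0}\le1$ on $K$, and $Q_{z^0}\le e^{-s/2}$ on $K\setminus[y]$. The degree of $Q_{z^0}$ and $\log|Q_{z^0}|$ are at most $\exp(\log^Cs)$. In particular $Q_{z^0}\ge0.99$ where $r\le e^{-3s_*}$.

\smallskip
\noindent{\it Step 2: the whole cylinder.}
The set $K\cap[y]$ is covered by $s^C$ sets of the form $\{r\le e^{-3s_*}\}$. With $z^0$ running over their centers, put $Q_0=1-\prod(1-Q_{z^0})$. Then $|Q_0-\one_{[y]}|\le1/20$ on $K$, and $|Q_0|\le e^{H_0}$ with $s\le H_0=\exp(\log^Cs)$.

By Cauchy's estimates, $|Q_0-\one_{[y]}(z)|\le1/10$ on the complex ball of radius $\delta=e^{-2H_0}$ about $\pi z$, for every $z\in K$. Balls with different values of $\one_{[y]}(z)$ are thus disjoint.

The polynomial $f(t)=3t^2-2t^3$ satisfies $f(1-t)=1-f(t)$, and $|f(t)|\le4|t|^2$ for $|t|\le1/2$. Let $Q=f^{\circ i}\circ Q_0$, where $20H_0\le2^i<40H_0$. Then $\log|Q|\le CH_0^3$, and $|Q-\one_{[y]}(z)|\le e^{-10H_0}$ on each of the balls.

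Multiply this difference by a smooth cutoff that equals $1$ within $\delta/4$ of $\pi(K)$ and vanishes beyond $\delta/2$. The result is a potential $E$ with $\|E\|\le C\delta^{-2}e^{-10H_0}\le e^{-s}$. By S1), $Q=\one_{[y]}+E$ wherever $\omega(\cdot,K)\ge CH_0$. \qed

\section{Further discussions on other Axiom A flows}\label{S:further}

Hypotheses H1) and H2) were used only near the support of the minimizing measure. This gives a statement for all analytic Axiom A sets in dimension three.

\begin{thm}
Let $\Lambda$ be any Axiom A set of an analytic flow on a closed three-manifold, and let $u_0\in C^2(M)$. Almost surely $u_0+\mathbf g$ has a unique minimizing measure. Almost surely it is locked, unless the two nonzero Lyapunov exponents of that measure add up to zero.
\end{thm}

\begin{proof}
Uniqueness was proved without H1) and H2). Condition H1) holds because $E^u$ is a line.

Suppose the sum of the exponents is negative. The support $K$ is uniquely ergodic, so H2a) holds on $K$. It then holds on the maximal invariant set of a small neighborhood of $K$. Thus $K$ is a closed orbit or lies in a piece with properties S1)--S5). Countably many such pieces suffice, and the proof of Theorem \ref{T:main} applies. If the sum is positive, reverse time.
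\end{proof}

Two cases are not covered by this paper. The first is the conservative case with a non-analytic stable foliation, such as the geodesic flow of a surface of variable negative curvature. There S4) is not available, and the terms along the core of a circuit can compete with the term used in Lemma \ref{L:visible}.

The second case is that of non-conformal bundles. There the size of an exchange of futures depends on the direction in which the futures separate, and not only on their common word. For general Axiom A flows and analytic observables, the conjecture remains open.

\end{document}
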